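\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\title[An Arbitrary Modulus of Continuity]{Removable Sets and
Boundary Derivatives for an Arbitrary Modulus of Continuity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\B}{\mathbb{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\lip}{\operatorname{lip}}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\begin{abstract}
We study continuous functions that are holomorphic off a compact plane
set $E$, with no assumption on their modulus of continuity. Each such
function can be replaced by the Cauchy transform of a positive measure
on $E$, in a way that preserves the size of the derivative at infinity
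and multiplies the modulus of continuity by at most an absolute
constant, at all scales at once. This gives a real-variable description
of the removable sets for every modulus, and shows that the associated
capacities are countably semiadditive. We determine the moduli for which
Hausdorff measure decides removability. For all others, removability is
not even affinely invariant. As an application, we characterise the
boundary points that admit a bounded point derivation, and evaluate the
derivation by difference quotients.
\end{abstract}

\maketitle

\section{Introduction}
Our starting point is O'Farrell's paper \cite{OF1} on boundary
derivatives of analytic Lipschitz functions. Let $U\subset\C$ be bounded
and open, let $b$ be a boundary point, and put
$$A_n=\{z:2^{-n-1}\le|z-b|\le2^{-n}\}.$$
Together with earlier work of Lord and O'Farrell \cite{LO}, that paper
gives the following, in which $M_*^{1+\alpha}$ is lower Hausdorff content.

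\begin{theorem}[\cite{LO,OF1}]\label{T:old}
For $0<\alpha<1$, the algebra of $\lip\alpha$ functions holomorphic on
$U$ has a nonzero continuous point derivation at $b$ if and only if
$\sum4^nM_*^{1+\alpha}(A_n\setminus U)<\infty$. In that case the
normalised derivation is the limit of the difference quotients along a
set of full area density at $b$.
\end{theorem}

Hallstrom \cite{Ha} and Wang \cite{Wa} had proved similar results for the
uniform norm, using analytic capacity. A criterion of this kind is useful
only in so far as the capacity is understood; see \cite{OF2} for a survey
of the programme of matching problems with capacities. We shall identify
the capacity that belongs to an arbitrary modulus of continuity.

A \emph{modulus} is a nondecreasing function
$\omega:(0,\infty)\to(0,\infty)$ such that $\omega(0+)=0$ and
$\omega(t)/t$ is nonincreasing. For $f:\C\to\C$ write
$$\omega_f(t)=\sup_{|z-w|\le t}|f(z)-f(w)|,\qquad
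\|f\|_\omega=\sup_{t>0}\frac{\omega_f(t)}{\omega(t)}.$$
Let $\lip\omega$ consist of the bounded $f$ with
$\omega_f(t)=o(\omega(t))$ as $t\downarrow0$. For compact $E$, let
$\cA(E)$ be the space of continuous functions on $\C$ that are holomorphic
off $E$ and vanish at infinity. Put $f'(\infty)=\lim zf(z)$ and
$$\gamma_\omega(E)=\sup\{|f'(\infty)|:f\in\cA(E),\ \|f\|_\omega\le1\}.$$
Define $\gamma^0_\omega$ in the same way, allowing only $f\in\lip\omega$.
Extend both to Borel sets by taking suprema over compact subsets. We call
$E$ \emph{$\omega$-removable} if, for each open $V$, each $f$ with
$\|f\|_\omega<\infty$ that is holomorphic on $V\setminus E$ is holomorphic
on $V$.

Three cases are understood. Let $h(t)=t\omega(t)$, and let $\cH^h$ be the
corresponding Hausdorff measure. Dolzhenko \cite{Do} showed that
$\cH^h(E)=0$ implies removability. His proof of the converse for
$t^\alpha$ applies whenever $\omega$ is \emph{regular}, meaning that for
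some $N$,
\begin{equation}\label{E:regular}
2\omega(t)\le\omega(Nt)\le\tfrac12N\omega(t)\quad\text{for all small }t.
\end{equation}
Uy \cite{Uy} proved the converse for $\omega(t)=t$. At the other extreme,
Tolsa solved Painlev\'e's problem for bounded functions \cite{T1} and for
continuous functions \cite{T2}: positive measures suffice to compute the
capacities, up to constants, and the capacities are semiadditive. For the
remaining moduli, such as $1/\log(e+1/t)$ and $t\log(e+1/t)$, we know of no
earlier description of the removable sets and no proof of semiadditivity.

Our main theorem covers all moduli simultaneously. We write
$$\hat\mu(z)=\frac1\pi\int\frac{d\mu(\zeta)}{z-\zeta},$$
and identify $\hat\mu$ with its continuous representative when it has one.

\begin{theorem}\label{T:main}
There is an absolute constant $C$ such that the following hold for every
compact $E\subset\C$.
\begin{enumerate}
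\item[(a)] For each $f\in\cA(E)$ there is a positive measure $\mu$ on $E$
with
$$\hat\mu'(\infty)=|f'(\infty)|,\qquad
\omega_{\hat\mu}(t)\le C\omega_f(t)\quad(t>0).$$
\item[(b)] For each compactly supported positive measure $\sigma$ with
$\hat\sigma$ continuous, there is a positive measure $\mu$ on $E$ with
$$\mu(E)=\sigma(E),\qquad
\omega_{\hat\mu}(t)\le C\omega_{\hat\sigma}(t)\quad(t>0).$$
\end{enumerate}
\end{theorem}

This yields a solution of Painlev\'e's problem for each modulus, in terms
of one growth condition and two balance conditions. We denote closed discs
by $\B(z,r)$.

\begin{corollary}\label{C:main}
Let $\omega$ be a modulus and $E$ be compact. The following are equivalent.
\begin{enumerate}
\item $E$ is not $\omega$-removable.
\item $\gamma_\omega(E)>0$.
\item $E$ carries a nonzero positive measure $\mu$ such that, for all
$z\in\C$ and $0<s<r$,
\begin{equation}\label{E:three}
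\begin{gathered}
\mu(\B(z,r))\le r\omega(r),\\
\Bigl|\int_{s<|\zeta-z|\le r}\frac{d\mu(\zeta)}{\zeta-z}\Bigr|\le\omega(r),
\qquad
\Bigl|\int_{|\zeta-z|>r}\frac{d\mu(\zeta)}{(\zeta-z)^2}\Bigr|
\le\frac{\omega(r)}r.
\end{gathered}
\end{equation}
\end{enumerate}
Moreover, $\gamma_\omega(E)$ is comparable to the supremum of $\mu(E)$ over
the positive measures on $E$ satisfying \eqref{E:three}, and
$$\gamma_\omega\Bigl(\bigcup_jE_j\Bigr)\le C\sum_j\gamma_\omega(E_j),\qquad
\gamma^0_\omega\Bigl(\bigcup_jE_j\Bigr)\le C\sum_j\gamma^0_\omega(E_j)$$
for each sequence of Borel sets. The constants are absolute.
\end{corollary}

The removable sets for bounded functions are invariant under bilipschitz
maps \cite{T3}, so one might hope to replace the balance conditions by
something similarly invariant, such as curvature. This is impossible
outside the cases of Dolzhenko and Uy.

\begin{theorem}\label{T:linear}
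If $\omega$ is regular, or $\omega(t)/t$ is bounded, then the
$\omega$-removable compact sets are those with $\cH^h(E)=0$. For every other
modulus there is a compact set $E$, with $0<\cH^h(E)<\infty$, such that $E$
is not $\omega$-removable, but $L(E)$ is $\omega$-removable for every
invertible real-linear map $L$ that is not a similarity.
\end{theorem}

Finally, we return to boundary derivatives. Let $A_\omega(U)$ be the Banach
algebra of functions in $\lip\omega$ that are holomorphic on $U$, with norm
$\|f\|_\infty+\|f\|_\omega$. If $\omega(t)/t$ is bounded, it contains only
constants.

\begin{theorem}\label{T:derivative}
Let $\omega$ be a modulus with $\omega(t)/t$ unbounded. The following are
equivalent.
\begin{enumerate}
\item $A_\omega(U)$ has a nonzero continuous point derivation at $b$.
\item $\int|z-b|^{-2}d\mu(z)<\infty$ for every compactly supported positive
measure $\mu$ on $\C\setminus U$ with $\hat\mu\in\lip\omega$.
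\item $\sum_{n\ge1}4^n\gamma^0_\omega(A_n\setminus U)<\infty$.
\item Some $E\subset U$ of full area density at $b$ has the property that
$$\lim_{E\ni a\to b}\frac{f(a)-f(b)}{a-b}$$
exists for every $f\in A_\omega(U)$.
\end{enumerate}
When these hold, the limit in \textup{(4)} is the derivation, suitably
normalised.
\end{theorem}

The idea of the main proof is as follows. The scales can be grouped into
blocks, on each of which $\omega$ is nearly constant or nearly linear. This
device is familiar in interpolation theory; see \cite{Ja}. On a single
block we are in the setting of Tolsa or of Uy. Their theorems cannot simply
be applied block after block, since each application may lose a fixed
fraction of the mass. We therefore prove versions that \emph{lose no mass}:
a complex density $\tau$ is replaced by a positive one that lies below
$|\tau|$ and has integral $|\int\tau|$. The mass can then be passed down
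through all the blocks. Tolsa's theorem for bounded functions is an
ingredient of the proof. The method of dualising a weak-type inequality is
due to Uy \cite{Uy} and to Davie and \O ksendal \cite{DO}.

Section \ref{S:prelim} deduces the corollary from the main theorem.
Section \ref{S:tools} collects the results we quote, and
Section \ref{S:dual} proves the versions without loss of mass. The three
theorems are proved in Sections \ref{S:proof}, \ref{S:linear} and
\ref{S:derivative}.

\section{Preliminaries}\label{S:prelim}

\subsection{Standing Conventions}
The letters $C$ and $c$ denote positive constants, which are absolute unless
we say otherwise. We write $|S|$ for the area of $S$, and $\cD$ for the
complex test functions. Integrals with no measure indicated are taken with
respect to area. The Cauchy transform $\hat T=\frac1{\pi z}*T$ of a
compactly supported distribution satisfies $\dbar\hat T=T$.

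Fix a radial $\kappa\in\cD$, supported in $\B(0,1)$, with $\kappa\ge0$ and
$\int\kappa=1$, and equal to a positive constant on $\B(0,\frac12)$. Put
$\kappa_r(z)=r^{-2}\kappa(z/r)$. Then
\begin{gather}
\hat\kappa_r(z)=\frac1{\pi z}\quad(|z|\ge r),\qquad
|\hat\kappa_r|\le\frac Cr,\qquad|\nabla\hat\kappa_r|\le\frac C{r^2},
\label{E:kappa}\\
|f-\kappa_r*f|\le\omega_f(r),\qquad
|\nabla(\kappa_r*f)|\le C\omega_f(r)/r.\label{E:smooth}
\end{gather}
Each modulus is continuous and satisfies
\begin{equation}\label{E:concave}
\omega(r)\min\{1,t/r\}\le\omega(t)\qquad(r,t>0).
\end{equation}
If $f$ is uniformly continuous and nonconstant, then
$\sup_{\lambda\ge1}\omega_f(\lambda t)/\lambda$ is a modulus lying between
$\omega_f$ and $2\omega_f$. Bounds for $\omega_{\hat\mu}$ are preserved
under weak-star limits of measures carried by a fixed disc.

\subsection{Localisation}
Call $\eta\in\cD$ \emph{adapted to} $\B(a,r)$ if it is supported there and
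$|\nabla^j\eta|\le Cr^{-j}$ for $j=0,1,2$. Vitushkin's operator is
$$V_\eta f=(\eta\,\dbar f)^\wedge
=\eta\cdot(f-k)-\bigl((f-k)\dbar\eta\bigr)^\wedge,$$
where $k$ is any constant. The following estimates are standard.

\begin{lemma}\label{L:local}
Let $\eta$ be adapted to $\B(a,r)$. Then
$\|V_\eta f\|_\infty\le C\|f\|_\infty$ for $f\in L^\infty$. If $f$ is
uniformly continuous, then $\|V_\eta f\|_\infty\le C\omega_f(r)$ and
$\omega_{V_\eta f}\le C\omega_f$.
\end{lemma}

\begin{proof}
If $q$ is supported in a disc of radius $2r$, then
$\|\hat q\|_\infty\le Cr\|q\|_\infty$. This gives the first two bounds, on
taking $k=0$ and $k=f(a)$. For the third it remains to consider increments
of length $t\le r$. Take $k=f(a)$. Since $t\omega_f(r)/r\le2\omega_f(t)$,
these increments are at most $C\omega_f(t)$ for $\eta\cdot(f-k)$, and at
most $C\omega_f(t)/r$ for $(f-k)\dbar\eta$. The Cauchy transform commutes
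with translations, so the bound follows.
\end{proof}

\subsection{Positive Measures}
\begin{lemma}\label{L:three}
Let $\mu$ be a compactly supported positive measure. If \eqref{E:three}
holds, then $\|\hat\mu\|_\omega\le C$. If $\|\hat\mu\|_\omega\le1$, then
\eqref{E:three} holds for $c\mu$.
\end{lemma}

\begin{proof}
Put $f_r=\kappa_r*\hat\mu$. By \eqref{E:smooth}, the bound
$\|\hat\mu\|_\omega\le1$ implies
\begin{equation}\label{E:two}
\|f_s-f_r\|_\infty\le C\omega(r)\quad(s<r),\qquad
\|\nabla f_r\|_\infty\le C\omega(r)/r.
\end{equation}
Conversely, \eqref{E:two} makes $f_s$ converge uniformly, and gives
$\omega_{\hat\mu}(r)\le C\omega(r)$. The bound for
$\dbar f_r=\kappa_r*\mu$ is equivalent, up to constants, to the growth
condition in \eqref{E:three}. Given that condition, \eqref{E:kappa} shows
that $-\pi(f_s-f_r)(z)$ and $-\pi\,\partial f_r(z)$ differ from the two
integrals in \eqref{E:three} by at most $C\omega(r)$ and $C\omega(r)/r$,
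respectively.
\end{proof}

\subsection{Proof of Corollary \ref{C:main}}
\begin{proof}
Liouville's theorem shows that (2) implies (1). If $V$ and $f$ witness (1),
choose $\eta\in\cD$, supported in $V$, with
$\langle\dbar f,\eta\rangle\ne0$. Then $V_\eta f$ belongs to $\cA(E)$ and
witnesses (2), by Lemma \ref{L:local}. The comparison of $\gamma_\omega(E)$
with the supremum, and hence the equivalence of (2) and (3), follows from
Theorem \ref{T:main}(a) and Lemma \ref{L:three}.

Let $K\subset\bigcup E_j$ be compact, and let $f\in\cA(K)$ have
$\|f\|_\omega\le1$. Part (a) of the theorem gives $\sigma$ with
$\omega_{\hat\sigma}\le C\omega_f$ and
$$\pi|f'(\infty)|=\sigma(K)\le\sum_j\sigma(E_j).$$
Part (b), applied to compact subsets of $E_j$, gives
$\sigma(E_j)\le C\gamma_\omega(E_j)$. Every function produced here has
modulus of continuity at most $C\omega_f$, so the argument also applies to
$\gamma^0_\omega$.
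\end{proof}

\section{Tools from Singular Integrals}\label{S:tools}

\subsection{The Cauchy Integral}
The analytic capacity $\gamma(K)$ of a compact set is the supremum of
$|f'(\infty)|=\lim|z(f(z)-f(\infty))|$ over functions holomorphic and bounded
by $1$ off $K$. We quote two theorems.

\begin{theorem}[Tolsa \cite{T1}]\label{T:Tolsa}
Each compact $K$ carries a positive measure $\mu$ with
$\|\hat\mu\|_\infty\le1$ and $\mu(K)\ge c\gamma(K)$.
\end{theorem}

Write $\hat\nu_\epsilon(z)$ for the integral defining $\hat\nu(z)$,
restricted to $|\zeta-z|>\epsilon$.

\begin{theorem}\label{T:T1}
Let $\mu$ be a finite positive measure with $\mu(\B(z,r))\le r$ and
$|\hat\mu_r(z)|\le1$ for all $z$ and $r$. Then
$\mu(\{|\hat\nu_\epsilon|>s\})\le C\|\nu\|/s$ for every finite complex
measure $\nu$ and all $\epsilon,s>0$.
\end{theorem}

This is the nonhomogeneous $T(1)$ theorem for an antisymmetric kernel,
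followed by the theorem that $L^2(\mu)$-boundedness implies weak type
$(1,1)$. These are due to Nazarov, Treil and Volberg \cite{NTV1,NTV2} and to
Tolsa; see \cite[Chapters 2, 3 and 9]{T4}.

For $\phi\in\cD$ put $P_0(\phi)=\int|\dbar\phi|$.

\begin{lemma}\label{L:weak}
Let $\mu$ be a positive Radon measure with
$|\int\phi\,d\mu|\le P_0(\phi)$ for all $\phi\in\cD$. Then
$\mu(\{|\phi|\ge s\})\le CP_0(\phi)/s$ for all $\phi\in\cD$ and $s>0$.
Consequently
$$\int\log(1+|\phi|^2)\,d\mu\le CP_0(\phi).$$
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, $\mu=\dbar F$ with $\|F\|_\infty\le1$. Choose
$\eta\ge0$, adapted to a large disc and equal to $1$ on the support of
$\phi$. Then $\mu'=\eta\mu$ has $\|\widehat{\mu'}\|_\infty\le C$, by Lemma
\ref{L:local}. Hence $\kappa_r*\mu'\le C/r$, so $\mu'(\B(z,r))\le Cr$. By
\eqref{E:kappa}, the truncated Cauchy integrals of $\mu'$ are bounded by
$C$. Apply Theorem \ref{T:T1} to $c\mu'$ and $\nu=\dbar\phi$, noting that
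$\hat\nu_\epsilon\to\phi$ uniformly. The last assertion follows by
integrating the distribution function against $2s\,ds/(1+s^2)$.
\end{proof}

\subsection{Two Auxiliary Functions}
\begin{lemma}\label{L:cutoff}
Let $\phi\in\cD$ and $\epsilon>P_0(\phi)$. There is $\phi_0\in\cD$, equal to
$1$ near $K=\{|\phi|\ge\frac12\}$, with $P_0(\phi_0)\le C\epsilon$.
\end{lemma}

\begin{proof}
The measure in Theorem \ref{T:Tolsa} satisfies the hypothesis of Lemma
\ref{L:weak}, so $\gamma(K)\le CP_0(\phi)$. By normal families, some compact
neighbourhood $K'$ of $K$ has $\gamma(K')\le C\epsilon$. Take $\chi\in\cD$
equal to $1$ near a disc containing $K'$. By duality and Weyl's lemma, the
$L^1$ distance from $\dbar\chi$ to
$\{\dbar\eta:\eta\in C_c^\infty(\C\setminus K')\}$ is the supremum of
$|\int f\,\dbar\chi|$ over those $f$, holomorphic off $K'$, with
$\|f\|_\infty\le1$. This supremum is $\pi\gamma(K')$. Take
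$\phi_0=\chi-\eta$ for a suitable $\eta$.
\end{proof}

\begin{lemma}\label{L:outer}
Let $\phi\in\cD$ and $\epsilon>P_0(\phi)$. There is $\phi_1\in\cD$ with
$P_0(\phi_1)\le C\epsilon$ and $\re\phi_1\ge\log(1+|\phi|^2)$ on all of $\C$.
\end{lemma}

\begin{proof}
For real continuous $w$ of compact support, put
$$p(w)=\inf\{P_0(\psi):\psi\in\cD,\ \re\psi\ge w\}.$$
This functional is finite and sublinear. Choose a linear functional
dominated by $p$ and agreeing with it at $w_0=\log(1+|\phi|^2)$. Since
$p(w)=0$ for $w\le0$, this functional is a positive Radon measure $\mu$.
Since $p(\re\psi)\le P_0(\psi)$ for all $\psi\in\cD$, Lemma \ref{L:weak}
applies. Thus $p(w_0)=\int w_0\,d\mu\le CP_0(\phi)$.
\end{proof}

\subsection{The Beurling Transform}
The operator $Bu=\partial\hat u$ extends to an isometry of $L^2$, satisfies
$\int uBv=\int vBu$, and is of weak type $(1,1)$. The Calder\'on--Zygmund
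decomposition at height $1$ \cite[Chapter II]{St} gives, for each
$u\in L^1\cap L^2$, a function $g$ and a set $\Omega$ such that
\begin{equation}\label{E:CZ}
|\Omega|+\|g\|_1+\|g\|_2^2+\int_{\C\setminus\Omega}|B(u-g)|\le C\|u\|_1.
\end{equation}

\section{Duality and Truncation}\label{S:dual}

\subsection{Two Dual Pairs}
Let $W_0=\cD$, with the norm $P_0$. Let $W_1$ be the space of functions
$\phi=u_1+Bu_2$ with $u_1,u_2\in L^1\cap L^2$, and let $P_1(\phi)$ be the
infimum of $\|u_1\|_1+\|u_2\|_1$ over such representations. For a bounded
function $\tau$ of compact support, and $j=0,1$, put
$$N_j(\tau)=\sup\Bigl\{\Bigl|\int\tau\phi\Bigr|:
\phi\in W_j,\ P_j(\phi)\le1\Bigr\}.$$
By duality, $N_0(\tau)$ is the least uniform norm of a solution of
$\dbar F=\tau$. Bounded solutions differ from $\hat\tau$ by constants, and
$\hat\tau(\infty)=0$, so
$$\tfrac12\|\hat\tau\|_\infty\le N_0(\tau)\le\|\hat\tau\|_\infty.$$
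Also $N_1(\tau)=\max\{\|\tau\|_\infty,\|B\tau\|_\infty\}$, which is
comparable to $\|\nabla\hat\tau\|_\infty$.

If $\tau\ge0$ and $N_j(\tau)\le1$, then
\begin{equation}\label{E:square}
\int\min\{|\phi|^2,1\}\,\tau\le CP_j(\phi)\qquad(\phi\in W_j).
\end{equation}
For $j=0$ this follows from Lemma \ref{L:weak}. For $j=1$ it holds even with
$\tau$ replaced by $1$, because $B$ is of weak type.

\subsection{A Truncation Lemma}
The next lemma converts a bound for a real part into a bound for an
absolute value. It is essential that no constant multiplies
$(1-\re\phi)_+$.

\begin{lemma}\label{L:truncate}
Let $j\in\{0,1\}$, $\phi\in W_j$ and $\epsilon>P_j(\phi)$. There is
$\tilde\phi\in W_j$ with $P_j(\tilde\phi)\le C\epsilon$ and
$$|1-\tilde\phi|\le\min\{2,(1-\re\phi)_+\}.$$
\end{lemma}

\begin{proof}
Since $e^{-x-x^2}\le1-x$ for $|x|\le\frac12$, we have
\begin{equation}\label{E:exp}
\bigl|e^{-\phi-|\phi|^2}\bigr|\le1-\re\phi\le2
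\qquad\text{where }|\phi|\le\tfrac12.
\end{equation}

\emph{Case $j=0$.} Take $K$ and $\phi_0$ from Lemma \ref{L:cutoff}. Two
applications of Lemma \ref{L:outer} give $\phi_1\in\cD$ with
$P_0(\phi_1)\le C\epsilon$ and
$$\re\phi_1\ge\log(1+|\phi_0|^2)+\min\{|\phi|^2,1\}.$$
Put
$$\psi=(1-\phi_0^2)\,e^{-\phi-\phi_1},\qquad\tilde\phi=1-\psi\in\cD.$$
Then $\psi=0$ near $K$. Off $K$, \eqref{E:exp} gives
$|\psi|\le1-\re\phi\le2$, and we have
$$\dbar\psi=-2\phi_0e^{-\phi-\phi_1}\dbar\phi_0
-\psi\,(\dbar\phi+\dbar\phi_1).$$
There $|e^{-\phi}|\le2$ and $|2\phi_0e^{-\phi_1}|\le1$. Hence
$P_0(\tilde\phi)\le2(P_0(\phi_0)+P_0(\phi)+P_0(\phi_1))$, as required.

\emph{Case $j=1$.} We use the Calder\'on--Zygmund decomposition in the
manner of Bourgain \cite{Bo}. Write $\phi=u_1+Bu_2$ with
$\|u_1\|_1+\|u_2\|_1<\epsilon$, and take $g$ and $\Omega$ from \eqref{E:CZ}
for $u_2$. The set $K=\Omega\cup\{|\phi|>\frac12\}$ has area at most
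$C\epsilon$. Put $\tilde\phi=1$ on $K$, and
$\tilde\phi=1-e^{-\phi-|\phi|^2}$ elsewhere. Then $\tilde\phi\in L^2$, and
the pointwise bound follows from \eqref{E:exp}. We have
$$\int_K|\tilde\phi-Bg|\le|K|+|K|^{1/2}\|g\|_2\le C\epsilon.$$
Off $K$,
$$|\tilde\phi-Bg|\le C|\phi|^2+|u_1|+|B(u_2-g)|,$$
and the integral of the right side over $\C\setminus K$ is at most
$C\epsilon$. Thus $\tilde\phi=(\tilde\phi-Bg)+Bg$ has
$P_1(\tilde\phi)\le C\epsilon$.
\end{proof}

\subsection{Replacement without Loss of Mass}
For $0\le x\le y$ define
$$\beta(x,y)=\frac12\Bigl(x+\frac{x^2}y\Bigr),\qquad\beta(0,0)=0.$$
This function is continuous and homogeneous of degree one, and
$x/2\le\beta(x,y)\le x$.

\begin{lemma}\label{L:replace}
Let $j\in\{0,1\}$, and let $\tau$ be bounded and compactly supported, with
$N_j(\tau)<\infty$. Define a function $m$ and a number $M$ in either of the
following ways:
\begin{enumerate}
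\item[(a)] $m=|\tau|$ and $M=|\int\tau|$;
\item[(b)] $m=\beta(\xi,\tau)$ and $M=\beta(\int\xi,\int\tau)$, where
$0\le\xi\le\tau$.
\end{enumerate}
Then there is a function $v$ with
$$0\le v\le m,\qquad\int v=M,\qquad N_j(v)\le CN_j(\tau).$$
\end{lemma}

\begin{proof}
We may take $N_j(\tau)=1$. We claim that, for an absolute constant
$\Lambda$,
\begin{equation}\label{E:dual}
M\le\int m\,(1-\re\phi)_++\Lambda P_j(\phi)\qquad(\phi\in W_j).
\end{equation}
Take $\epsilon>P_j(\phi)$, and $\tilde\phi$ from Lemma \ref{L:truncate}. In
case (a),
$$M\le\int|\tau|\,|1-\tilde\phi|+\Bigl|\int\tau\tilde\phi\Bigr|
\le\int m\,(1-\re\phi)_++C\epsilon.$$
In case (b), write $\xi=q\tau$ with $0\le q\le1$, and put
$$q_0=\int\xi\Big/\int\tau,\qquad V=\int(q-q_0)^2\tau,\qquad
u=\re\tilde\phi.$$
Then $\int m=M+V/2$ and $|m-\beta(q_0,1)\tau|\le\frac32|q-q_0|\tau$. Also
$|\int u\tau|\le C\epsilon$. Since $|\tilde\phi|\le3$, \eqref{E:square}
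gives $\int u^2\tau\le C\epsilon$. Therefore
$$\int m\,(1-\re\phi)_+\ge\int m\,(1-u)
\ge M+\frac V2-C\epsilon-C\sqrt{\epsilon V}\ge M-C\epsilon.$$
Letting $\epsilon\downarrow P_j(\phi)$ proves \eqref{E:dual} in both cases.

The set $\{v:0\le v\le m\}$ is convex and weakly compact in $L^2$. The
function
$$\Phi(v,\phi)=\int v\,(1-\re\phi)+\Lambda P_j(\phi)$$
is affine and continuous in $v$, and convex in $\phi$. By \eqref{E:dual} and
the minimax theorem \cite{Fan}, some $v$ in this set has
$\Phi(v,\phi)\ge M$ for all $\phi$. Taking $\phi=0$ gives $\int v\ge M$.
Taking large complex multiples of a given $\phi$ gives $N_j(v)\le\Lambda$.
Finally, multiply $v$ by a number in $[0,1]$ to make its integral $M$.
\end{proof}

\section{Proof of the Main Theorem}\label{S:proof}
We prove (a) and (b) together. In case (b), put $f=\hat\sigma$. Let
$\omega\ge\omega_f$ be a modulus with $\omega(t)/t$ unbounded. We shall find
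a positive measure $\mu$ on $E$ with $\|\hat\mu\|_\omega\le C$, whose mass is
at least $\pi|f'(\infty)|$ in case (a), and at least $\sigma(E)/2$ in case
(b).

This suffices. Multiplication by a number in $[0,2]$ makes the mass exactly
right. For $f\ne0$ we may take $\omega(t)=\omega^*(t)+\delta\sqrt t$, where
$\omega^*$ is a modulus between $\omega_f$ and $2\omega_f$, and pass to a
weak-star limit as $\delta\downarrow0$.

\subsection{The Blocks}
Choose $t_0>0$ so that $\dbar f$ is supported in $\B(0,t_0)$. Given $t_k$,
put
$$\omega_k=\omega(t_k),\qquad\ell_k=\omega(t_k)/t_k,$$
and let $t_{k+1}$ be the largest $t$ with $\omega(t)\le\omega_k/2$ and
$\omega(t)/t\ge2\ell_k$. Then $t_{k+1}\le t_k/4$, and one of the two defining
inequalities is an equality. Call $k$ \emph{flat} if
$\omega_{k+1}=\omega_k/2$. Otherwise $\ell_{k+1}=2\ell_k$, and we call $k$
\emph{linear}. In either case
\begin{equation}\label{E:block}
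\min\{\omega_k,\ell_{k+1}s\}\le2\omega(s)\qquad(t_{k+1}\le s\le t_k).
\end{equation}
Summing geometric series on either side of the block containing $s$ gives
\begin{equation}\label{E:sum}
\sum_{k\ge0}\min\{\omega_k,\ell_{k+1}s\}\le6\omega(s)\qquad(s>0).
\end{equation}

\subsection{The Local Replacements}
The infinite convolution $\rho_k=\kappa_{t_k}*\kappa_{t_{k+1}}*\cdots$ is a
smooth probability density supported in $\B(0,2t_k)$. Put
$T_k=\dbar(\rho_k*f)$. Then
\begin{equation}\label{E:mart}
T_k=\kappa_{t_k}*T_{k+1},\qquad\|\rho_k*f\|_\omega\le1,\qquad
|\nabla(\rho_k*f)|\le C\ell_k.
\end{equation}
In case (a), put $m_k=|T_k|$. In case (b), put $S_k=\rho_k*(\sigma|_E)$, so
that $0\le S_k\le T_k$ and $S_k=\kappa_{t_k}*S_{k+1}$, and put
$m_k=\beta(S_k,T_k)$.

In both cases $m_k$ is continuous and $0\le m_k\le C\ell_k$. Its support lies
in $\B(0,3t_0)$ and within distance $2t_k$ of $E$. Moreover, $\int m_0$ is at
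least the mass we want.

For $a\in\C$ put $\eta_{k,a}(z)=\kappa((z-a)/t_k)$.

\begin{lemma}\label{L:pieces}
For each $k$ and $a$ there is a function $v=v_{k,a}$ such that
\begin{gather}
0\le v\le\eta_{k,a}m_{k+1},\qquad\int v=t_k^2m_k(a),\label{E:mass}\\
|\hat v|\le C\omega_k,\qquad
|\nabla(\kappa_{t_{k+1}}*\hat v)|\le C\ell_{k+1}.\label{E:size}
\end{gather}
The map $a\mapsto v_{k,a}\in L^2$ may be taken to be Borel.
\end{lemma}

\begin{proof}
Let $\tau=\eta_{k,a}T_{k+1}$, and in case (b) let $\xi=\eta_{k,a}S_{k+1}$.
The quantities in Lemma \ref{L:replace} are then $m=\eta_{k,a}m_{k+1}$ and
$M=t_k^2m_k(a)$. Lemma \ref{L:local}, applied to $\rho_{k+1}*f$, and
\eqref{E:mart} give
$$|\hat\tau|\le C\omega_k,\qquad|\nabla\hat\tau|\le C\ell_{k+1}.$$

If $k$ is flat, use Lemma \ref{L:replace} with $j=0$. We get \eqref{E:mass}
and the first bound in \eqref{E:size}. The second follows because
$\omega_k/t_{k+1}=2\ell_{k+1}$.

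If $k$ is linear, use $j=1$. We get \eqref{E:mass} and the second bound. The
first follows because $v\le C\ell_{k+1}$ is supported in $\B(a,t_k)$, and
$\ell_{k+1}t_k=2\omega_k$.

For fixed $k$, all these functions lie in one ball of $L^2$, which is compact
and metrisable in the weak topology. The pairs $(a,v)$ satisfying
\eqref{E:mass} and \eqref{E:size} form a closed set with nonempty sections.
The Kuratowski--Ryll-Nardzewski theorem gives a Borel selection.
\end{proof}

\subsection{Passing the Mass Down}
Put $g_0=m_0$. Given $g_k$ with $0\le g_k\le m_k$, write $g_k=\theta_km_k$,
where $0\le\theta_k\le1$ and $\theta_k=0$ wherever $m_k=0$. Define
$$g_{k+1}=t_k^{-2}\int\theta_k(a)\,v_{k,a}\,da,$$
where $da$ denotes area. By \eqref{E:mass}, $0\le g_{k+1}\le m_{k+1}$ and
$\int g_{k+1}=\int g_k$. Indeed $g_{k+1}$ is obtained from $g_k$ by moving
mass through distances at most $t_k$.

We claim that
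\begin{equation}\label{E:growth}
\int_{\B(z,s)}g_k\le Cs\omega(s)\qquad(z\in\C,\ s\ge t_k).
\end{equation}
For $s\ge t_0$ this holds because the total mass is at most $Ct_0\omega_0$.
Otherwise $t_{j+1}\le s\le t_j$ for some $j<k$, and the left side is at most
$\int_{\B(z,3s)}g_{j+1}$. This is at most $C\ell_{j+1}s^2$. It is also at most
$C\omega_js$, since only the $a$ with $|a-z|\le4t_j$ contribute, and
$\int_{\B(z,3s)}v_{j,a}\le C\omega_js$ by \eqref{E:size} and Green's formula.
Now \eqref{E:block} gives \eqref{E:growth}.

\subsection{Estimate for the Cauchy Transform}
Let $\mu_k=\kappa_{t_k}*g_k$. We show that $\|\hat\mu_n\|_\omega\le C$ for
all $n$. By \eqref{E:kappa}, $|\hat\mu_0|\le C\omega_0$ and
$|\nabla\hat\mu_0|\le C\ell_0$, so $\|\hat\mu_0\|_\omega\le C$ by
\eqref{E:concave}.

Fix $z\ne w$, and put $r=|z-w|$. We have
$$\hat\mu_{k+1}-\hat\mu_k=t_k^{-2}\int\theta_k(a)F_a\,da,\qquad
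F_a=\bigl(\kappa_{t_{k+1}}*v_{k,a}-m_k(a)\eta_{k,a}\bigr)^\wedge.$$
Let $\Delta_k$ be the absolute difference between the values of
$\hat\mu_{k+1}-\hat\mu_k$ at $z$ and $w$. By \eqref{E:size} and
\eqref{E:kappa},
\begin{equation}\label{E:near}
|F_a|\le C\omega_k,\qquad|\nabla F_a|\le C\ell_{k+1}.
\end{equation}
The function $\dbar F_a$ is supported in $\B(a,2t_k)$, has integral zero, and
has $L^1$ norm at most $2t_k^2m_k(a)$. So for $|x-a|\ge3t_k$,
\begin{equation}\label{E:far}
\frac{\theta_k(a)}{t_k^2}|F_a(x)|\le\frac{Ct_kg_k(a)}{|x-a|^2},\qquad
\frac{\theta_k(a)}{t_k^2}|\nabla F_a(x)|\le\frac{Ct_kg_k(a)}{|x-a|^3}.
\end{equation}

\subsubsection{Case $r\le t_k$}
By \eqref{E:near}, the $a$ with $|a-z|\le5t_k$ contribute at most
$C\min\{\omega_k,\ell_{k+1}r\}$ to $\Delta_k$. By \eqref{E:far} and the bound
$g_k\le C\ell_k$, the others contribute at most $C\ell_kr$. Hence
$\Delta_k\le C\min\{\omega_k,\ell_{k+1}r\}$, and by \eqref{E:sum} these terms
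sum to at most $C\omega(r)$.

\subsubsection{Case $r>t_k$}
For $|a-z|>5r$, use the gradient bound in \eqref{E:far} along $[z,w]$. By
\eqref{E:growth}, the contribution is at most
$$Crt_k\int_r^\infty\frac{\omega(s)}{s^3}\,ds\le Ct_k\frac{\omega(r)}r.$$
For $|a-z|\le5r$, estimate $F_a(x)$ separately at $x=z$ and $x=w$. Use
\eqref{E:near} when $|a-x|\le3t_k$, and use \eqref{E:far} and
\eqref{E:growth} when $3t_k<|a-x|\le6r$. Altogether,
$$\Delta_k\le C\Bigl(\omega_k+t_k\frac{\omega(r)}r
+t_k\int_{t_k}^r\frac{\omega(s)}{s^2}\,ds\Bigr).$$
The first two terms sum to at most $C\omega(r)$ over the $k$ with $t_k<r$.
For the third, put $t_{-1}=\infty$. If $t_j<s\le t_{j-1}$, then
$\sum_{t_k<s}t_k\le2t_j$. Therefore
$$\sum_{t_k<r}t_k\int_{t_k}^r\frac{\omega(s)}{s^2}\,ds
\le2\sum_{t_j<r}\omega(\min\{t_{j-1},r\})\le6\omega(r).$$

\medskip
Thus $\sum_k\Delta_k\le C\omega(r)$, and $\|\hat\mu_n\|_\omega\le C$. Each
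$\mu_n$ is positive, has mass $\int m_0$, and is supported within distance
$3t_n$ of $E$. Any weak-star cluster point is the measure we want. This
proves Theorem \ref{T:main}.\qed

\section{Proof of Theorem \ref{T:linear}}\label{S:linear}

\subsection{The Classical Cases}
The first assertion is due to Dolzhenko and Uy, and we can read it off from
what has been proved. The growth condition in \eqref{E:three} shows that a
nonremovable set has $\cH^h(E)>0$. Conversely, suppose $\cH^h(E)>0$.
Frostman's lemma gives a nonzero measure on $E$ with that growth condition.
If $\omega$ is regular, then
$$\int_0^r\frac{\omega(s)}s\,ds+r\int_r^1\frac{\omega(s)}{s^2}\,ds
=O(\omega(r))\qquad(r\downarrow0),$$
so a small multiple of the measure satisfies \eqref{E:three}. If
$\omega(t)/t$ is bounded, then $|E|>0$, and we apply Theorem \ref{T:main}(b)
to area measure on a disc containing $E$.

From now on, $\omega(t)/t$ is unbounded and $\omega$ is not regular. Each
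inequality in \eqref{E:regular} persists when $N$ is increased. So one of
them fails for every $N$, at arbitrarily small $t$. Put $p=1$ if the first
does, and $p=2$ otherwise. For $R>0$, let $r(R)$ be the least $r>0$ with
$$\omega(r)\ge\frac{\omega(R)}2\quad(p=1),\qquad
\frac{\omega(r)}r\le\frac{2\omega(R)}R\quad(p=2),$$
and put $\varepsilon(R)=r(R)/R\le1$. Then $r(R)$ is nondecreasing, and
$\liminf_{R\downarrow0}\varepsilon(R)=0$.

Removability is preserved by similarities, including reflections. So it is
enough to consider the maps $Lz=z+s\bar z$ with $0<|s|<1$.

\subsection{A Model Measure}
Write $z=|z|e^{i\theta}$. Let $\lambda$ be the probability measure with
density proportional to
$$\kappa(z)\,|z|^{p-2}\bigl(1+\cos((p+2)\theta)\bigr),$$
and let $L_\sharp\lambda$ be its image under $L$.

\begin{lemma}\label{L:model}
If $p=1$, then $\hat\lambda$ is bounded, but $\widehat{L_\sharp\lambda}$ is
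not. If $p=2$, then $\hat\lambda$ is bounded and Lipschitz, but
$\widehat{L_\sharp\lambda}$ is not Lipschitz.
\end{lemma}

\begin{proof}
We have
$$\dbar\bigl(|z|^{p-1}e^{i(k-1)\theta}\bigr)
=\frac{p-k}2|z|^{p-2}e^{ik\theta}.$$
Using $k=0$ and $k=\pm(p+2)$, we see that $\lambda=\kappa\,\dbar F$, where $F$
is bounded if $p=1$, and Lipschitz if $p=2$. Lemma \ref{L:local} gives the
assertions about $\hat\lambda$.

Since $\lambda(\B(0,r))\le Cr^p$, \eqref{E:kappa} gives, as $r\downarrow0$,
\begin{align*}
-\pi\,\partial^{p-1}\bigl(\kappa_r*\widehat{L_\sharp\lambda}\bigr)(0)
&=\int_{|z|>r}\frac{d\lambda(z)}{(Lz)^p}+O(1)\\
&=c\log\frac1r\int_0^{2\pi}
\frac{1+\cos((p+2)\theta)}{(e^{i\theta}+se^{-i\theta})^p}\,d\theta+O(1).
\end{align*}
Expansion in powers of $s$ shows that the last integral is $-p\pi s\ne0$.
\end{proof}

The \emph{piece with centre $a$ and radius $R$} is the image $\lambda_{a,R}$
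of $h(R)\,\kappa_{\varepsilon(R)}*\lambda$ under $z\mapsto a+Rz$. It has a
smooth density, mass $h(R)$, and support in $\B(a,2R)$. Its Cauchy transform
is bounded by $C\omega(R)$. The gradient of that transform is bounded by
$C\omega(R)/r(R)$ if $p=1$, and by $C\omega(R)/R$ if $p=2$. In both cases
\eqref{E:concave} gives
\begin{equation}\label{E:piece}
\|\hat\lambda_{a,R}\|_\omega\le C.
\end{equation}

\subsection{A Construction}
We construct measures $\mu_n$ on $\B(0,3)$, each a finite sum of pieces,
starting from $\mu_0=\lambda_{0,1}$. Suppose $\mu_n$ has density at most $M$.
Choose a small $R$, define $d$ by $Md^2=h(R)$, and take a square grid of mesh
$d$. For each square $Q$ with $\mu_n(Q)>0$, let $a_Q$ be its centre, and
define $R_Q\le R$ by $h(R_Q)=\mu_n(Q)$. Put
$$\mu_{n+1}=\sum_Q\lambda_{a_Q,R_Q}.$$
We claim that $R$ can be chosen so that:
\begin{enumerate}
\item[(i)] $\B(a_Q,4R_Q)$ lies in the interior of $Q$, and $d$ is at most
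$2^{-n-2}$ times the radius of each piece of $\mu_n$;
\item[(ii)] the pieces with $\varepsilon(R_Q)>2^{-n}$ have total mass at most
$2^{-n}$;
\item[(iii)] $\|\hat\mu_{n+1}\|_\omega\le
\max\{C,\|\hat\mu_n\|_\omega+2^{-n}\}$.
\end{enumerate}

As $R\downarrow0$ we have $d\to0$ and $R/d\to0$, so (i) holds for all small
$R$.

The squares with $\mu_n(Q)<\delta Md^2$ have total mass at most $CM\delta$.
For the others, $R_Q\ge\delta R$, and so
$\varepsilon(R_Q)\le\varepsilon(R)/\delta$. Fixing $\delta$ first, we see that
(ii) holds for some arbitrarily small $R$.

We show that (iii) holds for all small $R$. Write
$$\hat\mu_{n+1}-\kappa_d*\hat\mu_n=\sum_QG_Q,\qquad
G_Q=\bigl(\lambda_{a_Q,R_Q}-\kappa_d*(\mu_n|_Q)\bigr)^\wedge.$$
The transform of $\kappa_d*(\mu_n|_Q)$ is bounded by $CMd$, and its gradient
by $CM$. So, once $Md\le\omega(d)$, \eqref{E:piece} gives
$\|G_Q\|_\omega\le C$, and we have $|G_Q|\le C\omega(d)$. Since $\dbar G_Q$
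has integral zero,
$$|G_Q(z)|\le\frac{CMd^3}{|z-a_Q|^2},\qquad
|G_Q'(z)|\le\frac{CMd^3}{|z-a_Q|^3}\qquad(|z-a_Q|\ge4d).$$
If $z$ and $w$ both lie in this exterior region, they can be joined by a path
of length at most $2|z-w|$ that comes no closer to $a_Q$ than the nearer of
them. Only a bounded number of centres lie within $4d$ of $z$ or $w$. Summing
over the grid, we find that $G=\sum G_Q$ satisfies
$$\|G\|_\infty\le C\omega(d)+CMd\log\tfrac1d,\qquad
\omega_G(t)\le C\omega(t)+CM\min\{t,d\log\tfrac1d\}.$$
Hence $\|G\|_\infty\to0$ as $R\downarrow0$. Since $\omega(t)/t\to\infty$, we
also have $\|G\|_\omega\le C$ for small $R$. As $\hat\mu_n$ is Lipschitz,
there is $t_*>0$, independent of $R$, such that
$\omega_{\hat\mu_n}(t)\le\omega(t)$ for $t\le t_*$. Now
$\omega_{\hat\mu_{n+1}}\le\omega_{\hat\mu_n}+\omega_G$. Using the bound for
$\|G\|_\omega$ when $t\le t_*$, and that for $\|G\|_\infty$ when $t>t_*$, we
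obtain (iii).

Call $D=\B(a,3R)$ a \emph{disc of generation $n$} if $\lambda_{a,R}$ is a
piece of $\mu_n$. By (i), the discs of one generation are disjoint, even when
enlarged to radius $4R$, and each lies in a disc of the previous generation.
Let $E$ be the set of points that belong to a disc of every generation. The
$\mu_n$ converge weak-star to a measure $\mu$ on $E$ with $\mu(D)=h(R)$ for
each disc. Thus $\cH^h(E)<\infty$. By (iii), $\|\hat\mu\|_\omega<\infty$, so
$E$ is not removable and $\cH^h(E)>0$.

\subsection{The Images are Removable}
In this subsection constants may depend on $L$. Let $f\in\cA(L(E))$ have
$\|f\|_\omega\le1$. We show that $f=0$.

For each disc $D=\B(a,3R)$ take a cut-off $\eta_D$, adapted to $\B(La,8R)$,
equal to $1$ near $L(D)$ and supported in $L(\B(a,4R))$. The numbers
$\langle\dbar f,\eta_D\rangle$ are additive from one generation to the next,
and are at most $CR\omega(R)=C\mu(D)$ in absolute value. By the martingale
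convergence theorem, they equal $\int_Dg\,d\mu$ for some
$g\in L^\infty(\mu)$. For $\phi\in\cD$, integration by parts gives
$$\bigl|\langle\dbar f,\eta_D\cdot(\phi-\phi(La))\rangle\bigr|
\le C\|\nabla\phi\|_\infty R\,\mu(D).$$
Summing over a generation and passing to the limit, we get
$\dbar f=L_\sharp(g\mu)$.

Suppose $g\ne0$. The averages of $g$ over the discs of generation $n$
converge to $g$ in $L^1(\mu)$. In view of (ii), we can find a number $k\ne0$
and discs $D_i=\B(a_i,3R_i)$, of generations tending to infinity, such that
$$\varepsilon(R_i)\to0,\qquad
\frac1{\mu(D_i)}\int_{D_i}|g-k|\,d\mu\to0.$$
The measures $\mu$ and $\mu_n$ give equal mass to each square of the grid used
to construct $\mu_{n+1}$. So, by (i), the images of $g\mu|_{D_i}/h(R_i)$ under
$z\mapsto(z-a_i)/R_i$ converge weak-star to $k\lambda$. Hence the functions
$$F_i(z)=\frac{(V_{\eta_{D_i}}f)(La_i+R_iz)}{\omega(R_i)}$$
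converge to $k\widehat{L_\sharp\lambda}$ as distributions. By Lemma
\ref{L:local}, they are uniformly bounded, and
$\omega_{F_i}(t)\le C\omega(R_it)/\omega(R_i)$. When $p=2$, the last quantity
is at most $Ct$ for $t\ge\varepsilon(R_i)$. Thus $\widehat{L_\sharp\lambda}$ is
bounded, and is Lipschitz if $p=2$. This contradicts Lemma \ref{L:model}.

So $g=0$, $f=0$ and $\gamma_\omega(L(E))=0$.\qed

\section{Proof of Theorem \ref{T:derivative}}\label{S:derivative}
We follow the pattern of \cite{Ha,LO,OF1}, with Theorem \ref{T:main}
supplying the facts about the capacity. Constants may now depend on $\omega$.
Put $\gamma_n=\gamma^0_\omega(A_n\setminus U)$.

\subsection{The Derivation}
Let $\eta$ be adapted to $\B(b,r)$ and equal to $1$ near $b$. For
$f\in A_\omega(U)$, Lemma \ref{L:local} shows that $V_\eta f\to0$ in norm as
$r\downarrow0$. So the functions holomorphic near $b$ are dense.

Choose a bounded Lipschitz function $u$ that equals $z-b$ near the closure of
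$U$ and is bounded away from zero elsewhere. Each $f\in A_\omega(U)$
holomorphic near $b$ has the form $f(b)+f'(b)u+u^2g$ with $g\in A_\omega(U)$.
Hence (1) holds exactly when $f\mapsto f'(b)$ is bounded on this dense
subalgebra, and the normalised derivation is its extension. By the
Banach--Steinhaus theorem, (4) implies both (1) and the final assertion.

\subsection{Divergent Series}
Suppose (3) fails. Cut $A_n$ into eight equal closed sectors. By Corollary
\ref{C:main} and Theorem \ref{T:main}(a), the part of one of them outside $U$
carries a positive measure $\mu_n$ with
$$\hat\mu_n\in\lip\omega,\qquad\|\hat\mu_n\|_\omega\le1,\qquad
\|\mu_n\|\ge c\gamma_n.$$
The argument of $(z-b)^{-2}$ varies by at most $\pi/2$ on a sector, so
$|\hat\mu_n'(b)|\ge c4^n\|\mu_n\|$.

Given $K$ and $N$, choose finitely many $c_n\in[0,1]$, with $n\ge N$, so that
$\sum c_n4^n\|\mu_n\|=K$. Let $F=\sum e_n\hat\mu_n$, where $|e_n|=c_n$. Any two
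given points lie at distance at least $2^{-n-2}$ from $A_n$ for all but a
bounded number of $n$. Estimating the Cauchy kernel directly for those $n$,
we get
$$\omega_F(t)\le C\omega(t)+CK\min\{t,2^{-N}\}.$$
For large $N$ this gives $\|F\|_\omega\le C$, with $C$ independent of $K$, and
then $\|F\|_\infty\le C$ by the maximum principle.

A suitable choice of the arguments of the $e_n$ gives $|F'(b)|\ge cK$, so (1)
fails. The choice $e_n=c_n$ gives $F=\hat\sigma_K$, where $\sigma_K\ge0$ has
mass at most $C$ and $\int|z-b|^{-2}d\sigma_K\ge K$. Then
$\sum_j2^{-j}\sigma_{2^j}$ violates (2).

\subsection{Convergent Series}
Suppose (3) holds. For $\mu$ as in (2), Theorem \ref{T:main}(b) gives
$\mu(A_n)\le C\|\hat\mu\|_\omega\gamma_n$. Since $\mu$ has no atoms, (2)
follows. The same theorem, applied to area measure on $\B(b,1)$, gives
$|A_n\setminus U|\le C\gamma_n=o(4^{-n})$.

For $n\ge2$ put
$$A_n'=A_{n-1}\cup A_n\cup A_{n+1},\qquad
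\gamma_n'=\gamma^0_\omega(A_n'\setminus U).$$
By semiadditivity, $\sum4^n\gamma_n'<\infty$. Let $S_n$ be the open set of
$a\in U$ such that $|g(a)|>2^{-n}$ for some
$g\in\cA(A_n'\setminus U)\cap\lip\omega$ with $\|g\|_\omega\le1$. We claim that
\begin{equation}\label{E:except}
|S_n|^{1/2}\le C2^n\gamma_n'.
\end{equation}

Let $S\subset S_n$ be compact. We can choose such functions $g_a$, with
$\re g_a(a)>2^{-n}$, so that $a\mapsto g_a$ is constant on each set of a finite
Borel partition of $S$. Put
$$q_a(z)=\frac{g_a(z)-g_a(a)}{z-a},\qquad G=\int_Sq_a\,da.$$
Then $G\in\cA(A_n'\setminus U)\cap\lip\omega$, and $|G'(\infty)|\ge2^{-n}|S|$.
If $|w-a|\ge|z-a|$, then $|w-a|\ge|z-w|/2$, so
$$|q_a(z)-q_a(w)|\le\frac{\omega(|z-w|)}{|z-a|}
+\frac{\omega(|w-a|)\,|z-w|}{|w-a|\,|z-a|}
\le\frac{3\omega(|z-w|)}{|z-a|}.$$
Since $\int_S|z-a|^{-1}da\le C|S|^{1/2}$, we get $\|G\|_\omega\le C|S|^{1/2}$.
Thus $2^{-n}|S|\le C|S|^{1/2}\gamma_n'$, which proves \eqref{E:except}.

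It follows that $|S_n|=o(4^{-n})$. Hence
$$E=\bigcup_{m\ge4}E_m,\qquad
E_m=(U\cap A_m)\setminus\bigcup_{|n-m|\le2}S_n,$$
has full area density at $b$. To prove (4), it is enough to bound the
difference quotients at points of $E$, uniformly over the $f$ of norm at most
$1$ that are holomorphic near $b$.

For $n\ge2$ take $\eta_n$, supported in $A_n'$ and adapted to $\B(b,2^{1-n})$,
so that $\sum\eta_n=1$ for $0<|z-b|\le\frac14$. Put $f_n=V_{\eta_n}f$. Only
finitely many $f_n$ are nonzero. By Lemma \ref{L:local}, $f-\sum f_n$ is
bounded by $C$, and it is holomorphic for $|z-b|<\frac14$. So its difference
quotients on $E$ are bounded by $C$.

Let $a\in E_m$. If $|n-m|\ge3$, then $4^{-n}\eta_n(z)/((z-a)(z-b))$ is adapted
to $\B(b,2^{1-n})$. Lemma \ref{L:local} and the definition of $\gamma_n'$ give
$$\Bigl|\frac{f_n(a)-f_n(b)}{a-b}\Bigr|
=\frac1\pi\Bigl|\Bigl\langle\dbar f,\frac{\eta_n}{(z-a)(z-b)}
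\Bigr\rangle\Bigr|\le C4^n\gamma_n'.$$
If $|n-m|\le2$, the same reasoning gives $|f_n(b)|\le C2^n\gamma_n'$, while
$|f_n(a)|\le C2^{-n}$ because $a\notin S_n$. Adding, we obtain
$$\Bigl|\frac{f(a)-f(b)}{a-b}\Bigr|\le C+C\sum_n4^n\gamma_n',$$
and (4) follows.\qed

\section{Remarks}
\subsection{}
For $f\in\cA(E)$ we have
$\|f\|_\infty\le\sup_t\omega_f(t)\le2\|f\|_\infty$. So Theorem \ref{T:main}
includes the semiadditivity of continuous analytic capacity, which is due to
Tolsa \cite{T2}. Here it is deduced from the statement of his theorem for
bounded functions, without reopening the proof.

\subsection{}
Let $\omega$ be as in Theorem \ref{T:derivative}. If $A_\omega(U_1)$ and
$A_\omega(U_2)$ have nonzero continuous point derivations at a common boundary
point, then so does $A_\omega(U_1\cap U_2)$. This follows from condition (3)
and semiadditivity.

\subsection{}
The case $j=0$ of Lemma \ref{L:truncate} uses products and exponentials, and so
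depends on the complex structure. We have not proved an analogue of Theorem
\ref{T:main} for gradients of harmonic functions in higher dimensions.

\end{document}
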